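\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Unfoldings of resonant diffeomorphisms in any dimension]
{Normal forms and analytic moduli for unfoldings of resonant
diffeomorphisms in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
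\thanks{MSC-class. Primary: 37F46; Secondary: 32H50, 37G05, 37G10}
\maketitle

\section*{Abstract}
We classify analytically the unfoldings of semi-parabolic diffeomorphisms
of $(\C^{n},0)$ whose attracting multipliers are non-resonant, and the
unfoldings of resonant saddles of $(\C^{2},0)$. The codimension and the
number of parameters are arbitrary. Every such unfolding is the time-one map
of an explicit convergent periodic vector field. Its coefficients are
holomorphic in a full neighborhood of the central parameter, they form a
complete system of invariants modulo a diagonal action, and they are subject
to no compatibility condition. We deduce that two one-parameter unfoldings are
conjugated as soon as they are uniformly conjugated along a sequence of
parameters. The proofs use neither Fatou coordinates nor sectors.

\section{Introduction}
The subject of this paper is the analytic classification of unfoldings of
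resonant diffeomorphisms in dimension $n \geq 2$. An {\it unfolding} of a germ
of diffeomorphism $F_{0}$ of $(\C^{n},0)$ is a holomorphic germ
$F(x,y)=(x,F_{x}(y))$, where the parameter $x$ has any finite dimension.
We write $F \sim G$ if $F$ and $G$ are conjugated by a germ of diffeomorphism
$(x,h_{x}(y))$ with $h_{0}(0)=0$.

Let $\cR$ be the set of germs $F_{0}$ that have no non-constant formal first
integral and whose multipliers $\lambda=(\lambda_{1},\hdots,\lambda_{n})$
satisfy one of the following conditions.
\begin{itemize}
\item[(I)] {\it Semi-parabolic case.} The multiplier $\lambda_{1}$ is a root of
unity of order $q \geq 1$, and $|\lambda_{2}|,\hdots,|\lambda_{n}|$ are all
smaller than $1$ or all greater than $1$. Setting $\nu=q e_{1}$, every relation
$\lambda_{i}=\lambda^{\beta}$ with $\beta \in \N^{n}$ satisfies
$\beta-e_{i} \in \Z \nu$.
\item[(II)] {\it Resonant saddles.} We have $n=2$,
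$|\lambda_{1}|<1<|\lambda_{2}|$ and $\lambda^{\nu}=1$ for some
$\nu \in \N^{2} \setminus \{0\}$, which we choose minimal.
\end{itemize}
Here $0 \in \N$. In case (I) the absence of first integrals means that $0$ is an
isolated fixed point of $F_{0}^{\circ q}$, and the condition on the relations is
automatic for $n=2$. In particular $\cR$ contains all the semi-parabolic germs
of dissipative H\'enon maps.

\begin{main}
Let $F$ and $G$ be one-parameter unfoldings with $F_{0} \in \cR$. Then
$F \sim G$ if and only if there exist $r>0$, a sequence $x_{l} \to 0$ of
non-zero parameters and holomorphic maps $h_{l}:B(0,r) \to B(0,1/r)$ such that
\[ h_{l} \circ F_{x_{l}} = G_{x_{l}} \circ h_{l} \ \ {\rm near} \ 0, \qquad
h_{l}(0) \to 0, \qquad |\det dh_{l}(0)| \geq r . \]
\end{main}

In dimension one Rib\'on \cite{Rib} proved that a conjugacy on a fixed disc, for
every parameter of a punctured neighborhood of $0$, implies the conjugacy of the
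unfoldings. We only need a sequence of parameters. On the other hand the two
bounds on $h_{l}$, which Koebe's theorem provides in dimension one, become
necessary hypotheses (section \ref{sec:opt}).

The Main Theorem is a consequence of a description of the moduli space.
Choose logarithms $\Lambda_{i}$ of the multipliers and let $m_{0} \in \Z$ be given
by $\nu \cdot \Lambda + 2 \pi i m_{0}=0$. Denote $\tau=e^{2 \pi i t}$,
$u=y^{\nu} \tau^{m_{0}}$ and $\partial_{i}=\partial/\partial y_{i}$. The germ
$F_{0}$ is formally conjugated to the time-one map of a {\it model}
\[ X = \partial_{t} + \sum_{i=1}^{n} A_{i}(u) \, y_{i} \partial_{i}, \qquad
X(u)=u^{k+1}+a u^{2k+1}, \]
where $A$ is a polynomial with $A(0)=\Lambda$. The integer $k \geq 1$ is the
{\it codimension}. We attach to a monomial vector field
$y^{\beta} \tau^{m} y_{i} \partial_{i}$ its {\it degree} and its {\it frequency}
\[ \ell = \beta_{1}+\hdots+\beta_{n}, \qquad c = \beta \cdot \Lambda + 2 \pi i m . \]
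It is {\it resonant} if $c=0$. Denote $d=\nu_{1}+\hdots+\nu_{n}$ and $D=kd$.
For $T>0$ let $\cS_{T}$ be the space of series in the non-resonant monomials with
\begin{equation}
\label{equ:slice}
T|c| \leq \ell < T|c|+D ,
\end{equation}
plus a fixed $n(k+1)$-dimensional space of resonant vector fields.
Let $\cB_{T}$ be the explicit ball of convergent elements of $\cS_{T}$ defined in
section \ref{sec:nf}.

\begin{teo}
\label{teo:exi}
Let $F$ be an unfolding of $F_{0} \in \cR$. For every large enough $T$ there is
a holomorphic germ $x \mapsto Q_{x}^{F,T} \in \cB_{T}$ such that $F$ is
conjugated to the family of time-one maps of $X+Q_{x}^{F,T}$. The series
$Q_{0}^{F,T}$ has no resonant monomials.
\end{teo}

For instance, let $n=2$, $\lambda_{1}=1$, $k=1$ and $y=(z,w)$. The normal form is
\begin{align*}
\dot{z} &= \epsilon + z^{2} + a z^{3} + \sum_{j \geq 0, \, m \in \Z}
A_{j,m} \, z^{p+1-j} w^{j} e^{2 \pi i m t}, \\
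\dot{w} &= (b_{0}+b_{1}z) w + \sum_{j \geq -1, \, m \in \Z}
B_{j,m} \, z^{p-j} w^{j+1} e^{2 \pi i m t},
\end{align*}
where $(j,m) \neq (0,0)$, $p=\lceil T|j \Lambda_{2}+2 \pi i m| \rceil$, and
all the coefficients are holomorphic functions of $x$.

Let $\Sym$ be the group of pairs $g=(\gamma,\sigma) \in \C^{n} \times \C$ such
that the map $\Gamma_{g}(t,y)=(t+\sigma,e^{\gamma_{1}}y_{1},\hdots,
e^{\gamma_{n}}y_{n})$ preserves $X$. It acts on $\cS_{T}$ by
$g \cdot Q=\Gamma_{g}^{*} Q$. This multiplies each monomial by $e^{\chi(g)}$,
where $\chi(g)=\beta \cdot \gamma + 2 \pi i m \sigma$.

\begin{teo}
\label{teo:cla}
Let $F$ and $G$ be unfoldings of formally conjugated elements of $\cR$, and
construct their normal forms with the same model $X$. The following conditions
are equivalent.
\begin{enumerate}
\item $F \sim G$.
\item For some $T$ there is a holomorphic germ $x \mapsto g(x) \in \Sym$ such that
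$Q_{x}^{F,T}=g(x) \cdot Q_{x}^{G,T}$.
\item Such a germ exists for every large enough $T$.
\end{enumerate}
\end{teo}

Every holomorphic family in $\cB_{T}$ whose central member has no resonant
monomials defines an unfolding of an element of $\cR$. The next result says that
all its coefficients are true moduli.

\begin{teo}
\label{teo:uni}
There exists $T_{0}$, depending only on $X$, with the following property. Let
$T \geq T_{0}$ and let $Q_{x}$, $Q_{x}'$ be holomorphic germs with values in
$\cB_{T}$ such that $Q_{0}=Q_{0}'$ has no resonant monomials. The time-one maps of
$X+Q_{x}$ and $X+Q_{x}'$ are conjugated by a germ $(x,h_{x}(y))$ with $h_{0}=Id$ if
and only if $Q_{x}'=g(x) \cdot Q_{x}$ for a holomorphic germ $g$ with values in
$\Sym$ and $g(0)=0$.
\end{teo}

Fix $F_{0}$, and consider its unfoldings up to conjugacies that are trivial on
$x=0$. By theorem \ref{teo:uni} the holomorphic germs $Q_{x}$ through
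$Q_{0}^{F,T}$, modulo the diagonal action, inject into this moduli space. By
theorem \ref{teo:exi} each class is reached for all large $T$. Thus both the
classification problem and the realization problem are solved for $\cR$.

Let us compare with earlier work. In dimension one, complete invariants are
obtained by unfolding the \'Ecalle-Voronin modulus over sectors of the parameter
space (Marde\v{s}i\'c-Roussarie-Rousseau \cite{MRR}, Rib\'on \cite{Rib},
Rousseau \cite{Rou}). The data on different sectors must satisfy a compatibility
condition, identified in codimension one by Christopher and Rousseau \cite{CR}.
Rousseau and Teyssier \cite{RT} obtained normal forms depending holomorphically on
the parameter for unfoldings of planar saddle-node vector fields with an analytic
center manifold. This program is surveyed in \cite{Rou2}.

In higher dimension the known results concern mainly single germs. Ueda \cite{Ue}
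built Fatou coordinates for semi-parabolic germs of $\C^{2}$. Shaikhullina and
Voronin \cite{SV,Sh} classified the generic ones, and \'Ecalle \cite{Ec} developed
a resurgent theory of invariants for resonant germs. See \cite{CS} for recent
work on sectorial normalization. The bifurcations of semi-parabolic points were
studied by Bedford, Smillie and Ueda \cite{BSU} and by Dujardin and Lyubich
\cite{DL}, who obtain limits of iterates rather than conjugacy invariants.
To our knowledge no analytic classification of the unfoldings of any element of
$\cR$ was available.

The one-dimensional method meets three obstacles:
\begin{itemize}
\item There is in general no analytic center manifold, and the Ahlfors-Bers
theorem is not available.
\item The directions of the frequencies $c$ are dense in a half-plane or in the
plane, so the Stokes directions are not isolated.
\item For open sets of parameters $F_{x}$ has saddle points, with small divisors
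and dense resonances.
\end{itemize}
Our approach avoids them. In the homological equation the frequency $c$ dominates
in low degree and the nilpotent part of $X$ dominates in high degree. On a polydisc
the transition between these regimes causes a loss of derivatives. We use a
Banach algebra norm whose radius jumps at the transition degree $T|c|$, and the
loss disappears. The whole unfolding is then a small perturbation of $X$,
whatever the dynamics of $F_{x}$ may be.

Several ingredients come from elsewhere. Division by dominant monomials in
weighted $\ell^{1}$ norms is Grauert's technique \cite{Gr}. The number $k$ of
monomials left for each frequency reflects Malgrange's index theorem \cite{Ma}.
The resonant part of the normal form is modeled on Kostov's \cite{Ko}, and our
first normalization step is an averaging in the spirit of Neishtadt \cite{Ne}.
A large auxiliary constant, playing a role similar to that of $T$, appears in
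\'Ecalle's spherical synthesis \cite{Ec2} and in Teyssier's normal forms \cite{Te}.

The paper is organized as follows. Section \ref{sec:not} fixes the notations.
In section \ref{sec:for} we replace diffeomorphisms by periodic vector fields and
we study their formal properties. Section \ref{sec:hom} solves the homological
equation and section \ref{sec:nf} constructs the normal forms. In section
\ref{sec:inv} we show that they are infinitesimally rigid. Section \ref{sec:app}
contains the proofs of theorems \ref{teo:cla} and \ref{teo:uni} and of the Main
Theorem. Section \ref{sec:opt} discusses the hypotheses.

\section{Notations and definitions}
\label{sec:not}
Let $\Delta_{r}$ be the open polydisc of radius $r$ in $\C^{n}$. A {\it field} on
$\Delta_{r}$ is an expression $\xi=\sum \xi_{i} \, y_{i} \partial_{i}$ such that
the functions $y_{i} \xi_{i}$ are continuous on $(\R/\Z) \times \Delta_{r}$ and
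holomorphic in $y$. We identify $\xi$ with the vector $(\xi_{1},\hdots,\xi_{n})$
and we expand
\[ \xi_{i} = \sum \xi_{i,\beta,m} \, y^{\beta} \tau^{m}, \qquad
\beta+e_{i} \in \N^{n}, \ \ m \in \Z . \]
Such monomials are called {\it admissible}; their degree is at least $-1$.
The {\it order} of $\xi$ is the least degree of its monomials. The
terms $C^{1}$ and $C^{\infty}$ refer to the variable $t$.

A {\it system} is a vector field $V=\partial_{t}+\xi$ where $\xi$ is a field.
Its {\it time-one map} is its flow from $t=0$ to $t=1$. A {\it gauge} is a
$1$-periodic $C^{1}$ map $(t,y) \mapsto (t,H(t,y))$ that is biholomorphic in $y$.
Families of systems and of gauges are always holomorphic in the parameters.

For an exponent $(\beta,m)$ we denote
\[ j=\ell/d, \qquad \alpha=\beta-j\nu, \qquad
\langle \beta,m \rangle = 1+|m|+\textstyle\sum_{i} |\beta_{i}| . \]
The next lemma is our only use of conditions (I) and (II).

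\begin{lem}
\label{lem:ari}
An admissible monomial is resonant if and only if $(\beta,m) \in \Z(\nu,m_{0})$.
There is $C_{0}>0$ such that the non-resonant admissible monomials satisfy
\[ |c| \geq 1/C_{0}, \qquad \textstyle\sum_{i} |\alpha_{i}| \leq C_{0}|c|, \qquad
\langle \beta,m \rangle \leq C_{0}(|c|+|j|). \]
\end{lem}
\begin{proof}
The first claim is the hypothesis on the relations among the multipliers.
In case (I) we have $Re\, c=\sum_{i \geq 2} \beta_{i} \ln |\lambda_{i}|$, where the
logarithms have the same sign and $\beta_{i} \geq -1$. Moreover $\alpha$ is a
linear function of $\beta_{2},\hdots,\beta_{n}$. In case (II) we have
$\alpha_{1}+\alpha_{2}=0$ and
$Re\, c=\alpha_{1} \ln |\lambda_{1}/\lambda_{2}|$. In both cases
$\sum |\alpha_{i}| \leq C(1+|Re\, c|)$.

Hence a bound on $|c|$ leaves finitely many classes of $\beta$ modulo $\Z\nu$.
Each class gives values of $c$ in a single coset of $2 \pi i \Z$. So the set of
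frequencies is discrete, and the first two inequalities follow. The third one
follows from $\beta=j\nu+\alpha$ and $2 \pi i m=c-\beta \cdot \Lambda$.
\end{proof}

By lemma \ref{lem:ari} a resonant field is a vector of functions of $u$. We
decompose it as
\[ \xi = \phi \, e_{1}/\nu_{1} + \xi^{\perp}, \qquad \phi=\nu \cdot \xi, \qquad
\nu \cdot \xi^{\perp}=0 . \]
Set $j_{0}=-1$ if $\nu=e_{1}$ and $j_{0}=0$ otherwise. Admissibility means that
$\phi \in u^{j_{0}} \C\{u\}$ and $\xi^{\perp} \in \C\{u\}^{n}$. The resonant part of
$\cS_{T}$ is by definition the space given by
\[ \phi \in {\rm span}(u^{j_{0}},\hdots,u^{j_{0}+k-1},u^{2k}), \qquad
\xi^{\perp} \ \hbox{polynomial of degree} \leq k \ {\rm in} \ u . \]
We say that a field is {\it normalized} if, in its resonant part, the coefficient of
$u^{k}$ in $\phi$ and the constant term of $\xi^{\perp}$ vanish.

\section{Formal conjugation}
\label{sec:for}
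\subsection{Suspension}
The multipliers are distinct, so we can suppose that the linear part of $F_{0}$ is
the diagonal map $e^{\Lambda}$. Let $\theta:[0,1] \to [0,1]$ be a smooth function
that is equal to $0$ near $0$ and to $1$ near $1$. The isotopy
\[ \varphi_{x}^{t} = e^{t\Lambda} \circ
\left( Id + \theta(t) (e^{-\Lambda} \circ F_{x} - Id) \right), \qquad t \in [0,1], \]
joins $Id$ to $F_{x}$. Its generator is the linear field $\Lambda$ near $t=0$ and
$t=1$. We obtain a family of $C^{\infty}$ systems $V_{x}$ whose time-one maps are
the $F_{x}$. The system $V_{x}$ depends only on $F_{x}$, and $V_{0}$ has linear part
$\Lambda$.

Let $V$, $W$ be systems with flows $\varphi_{V}^{t}$, $\varphi_{W}^{t}$ starting at
time $0$. If $h$ conjugates their time-one maps then
\begin{equation}
\label{equ:gauge}
H(t,\cdot)=\varphi_{W}^{t} \circ h \circ (\varphi_{V}^{t})^{-1}
\end{equation}
is a gauge with $H^{*}W=V$. Conversely, if $H^{*}W=V$ then $H(0,\cdot)$ conjugates
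the time-one maps. Thus it suffices to classify families of systems up to gauges.

\subsection{The model}
\begin{pro}
\label{pro:prep}
There exist $k \geq 1$, $a \in \C$ and a polynomial $M$ of degree at most $k$, with
$M(0)=0$ and $\nu \cdot M \equiv 0$, having the following property. Let $X$ be the
model given by
\[ A(u)=\Lambda+\vartheta(u) e_{1}/\nu_{1}+M(u), \qquad \vartheta(u)=u^{k}+au^{2k}. \]
Then there are $C^{\infty}$ gauges $P$ such that $P^{*}V_{0}-X$ has arbitrarily
high order.
\end{pro}
\begin{proof}
Since $1/c$ is bounded, the Poincar\'e-Dulac procedure removes the non-resonant
monomials degree by degree, by means of $C^{\infty}$ gauges. We reach a formal
system $\partial_{t}+f(u)$ with $f(0)=\Lambda$. It maps $u$ to
$u \, \nu \cdot (f(u)-\Lambda)$. This series is not zero, since otherwise $F_{0}$
would have a formal first integral. Let $k+1$ be its order. A change of the
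variable $y_{1}$ of the form $y_{1} b(u)$, $b(0) \neq 0$, reduces this
one-dimensional vector field to $u \vartheta(u) \partial_{u}$. Finally the change
$y_{i} \mapsto y_{i} e^{h_{i}(u)}$ with $\nu \cdot h=0$ modifies $f^{\perp}$ by
$u \vartheta h'$, so it can remove all the terms of $f^{\perp}$ of degree greater
than $k$ in $u$.
\end{proof}

We say that a family of $C^{\infty}$ systems $V_{x}$ is {\it prepared} if $V_{0}-X$
has order at least $14D$. Every unfolding is conjugated to the family of time-one
maps of a prepared family. Two unfoldings with formally conjugated central germs
can be prepared with the same $X$. If $F_{0}=G_{0}$ we can use the same gauge $P$,
so that the central systems coincide.

\subsection{Symmetries}
The map $\Gamma_{g}$ multiplies $u$ by $\zeta=e^{\nu \cdot \gamma+2 \pi i m_{0}\sigma}$,
and $g \in \Sym$ if and only if $A(\zeta u) \equiv A(u)$. This forces $\zeta^{k}=1$.
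The identity component of $\Sym$ is the $n$-dimensional vector space
\[ \Sym^{0}=\{ \nu \cdot \gamma + 2 \pi i m_{0} \sigma = 0 \} . \]
Every $g \in \Sym$ is the sum of an element of $\Sym^{0}$ and a {\it rotation},
i.e.\ an element $(\gamma,0) \in \Sym$ with $\gamma \in (i\R)^{n}$.

Let $N$ be a system that is equal to $X$ or to $X+Q$ with $Q \in \cS_{T}$
convergent. Its monomials satisfy $|m| \leq C(2+\ell)$, by \eqref{equ:slice} and
lemma \ref{lem:ari}. So $N$ extends holomorphically to any strip $|Im\, t|<K$, for
$y$ small enough. The map
\[ \Psi_{g}^{N} = \Gamma_{g} \circ \exp(-\sigma \, \Gamma_{g}^{*}N) \]
preserves $t$ and satisfies $(\Psi_{g}^{N})^{*}N=\Gamma_{g}^{*}N$. It is a germ of
gauge if $N$ leaves $y=0$ invariant. The same holds for holomorphic germs $N_{x}$,
$g(x)$ if $N_{0}$ leaves $y=0$ invariant. Hence:

\begin{lem}
\label{lem:act}
Let $Q_{x} \in \cS_{T}$ and $g(x) \in \Sym$ be holomorphic germs, where $Q_{0}$
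vanishes on $y=0$. Then the families $X+Q_{x}$ and $X+g(x) \cdot Q_{x}$ are
equivalent by a gauge, which is the identity on $x=0$ if $g(0)=0$.
\end{lem}

For $g \in \Sym^{0}$ denote $Z_{g}=\sigma \partial_{t}+\sum \gamma_{i} y_{i}\partial_{i}$.
The derivative of $g \mapsto \Psi_{g}^{N}$ at $0$ is the field
\[ \Xi_{g}^{N}=Z_{g}-\sigma N . \]
We have $[\Xi_{g}^{N},N]=[Z_{g},Q]$, and $[Z_{g},\cdot]$ multiplies each monomial by
$\chi(g)$. In the resonant part of $\Xi_{g}^{N}$ the coefficient of $u^{k}$ in
$\phi$ is $-\sigma$. The constant term of its component $\perp$ is $\gamma^{\perp}$
plus a multiple of $\sigma$. This proves:

\begin{lem}
\label{lem:fix}
For every field $\xi$ there is a unique $g \in \Sym^{0}$ such that
$\xi-\Xi_{g}^{N}$ is normalized. It depends linearly on finitely many
coefficients of $\xi$, and holomorphically on $Q$.
\end{lem}

The next lemma describes the formal centralizer.

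\begin{lem}
\label{lem:cen}
Let $H$ be a gauge fixing $y=0$ with $H^{*}W=V$, where $V-X$ and $W-X$ have order at
least $14D$. Then there is $g \in \Sym$ such that
$(\Psi_{g}^{X})^{-1} \circ H=(y_{i}(1+h_{i}))_{i}$, where $h$ has order at least $12D$.
\end{lem}
\begin{proof}
We compute modulo terms of degree $\geq 14D$, so that $H$ preserves $X$. A
non-resonant term of least degree in $H$ would be annihilated by its frequency.
Hence $H=(y_{i} b_{i}(u))_{i}$. The series $\hat{u}=u \, b(u)^{\nu}$ preserves
$u\vartheta \partial_{u}$, so $\hat{u}=\zeta u+O(u^{k+1})$ with $\zeta^{k}=1$.
Moreover
\begin{equation}
\label{equ:cen}
u \vartheta(u) \, b_{i}'(u)/b_{i}(u) = A_{i}(\hat{u})-A_{i}(u) .
\end{equation}
The left hand side is $O(u^{k+1})$, thus $A(\zeta u) \equiv A(u)$ and
$(\ln b(0),0) \in \Sym$. Composing with the inverse of this symmetry we can suppose
$b(0)=(1,\hdots,1)$.

The gauge $\Psi^{X}_{(\sigma \Lambda,\sigma)}$ is tangent to the identity and maps
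$u$ to $u-\sigma u^{k+1}+\hdots$. So we can also suppose that $\hat{u}$ has no term
in $u^{k+1}$. Let $u^{l+1}$ be the lowest term of $\hat{u}-u$. As $l \neq k$, it
contributes a non-zero multiple of $u^{l+k+1}$ to the invariance equation of
$u\vartheta \partial_{u}$. Therefore $ld \geq 13D$. Now \eqref{equ:cen} implies that
$b_{i}-1$ has order at least $12D$.
\end{proof}

\section{The homological equation}
\label{sec:hom}
\subsection{Weights}
Let $\eta_{0}=1/(13D)$ and $0<\eta \leq \eta_{0}$. We use a small scale $s>0$,
related to $T$ by
\[ T=d \, s^{-D} . \]
From now on the constants $C$ depend only on $X$ and $\eta$, and $s$ is assumed to be
small in terms of $X$ and $\eta$. To any exponent $(\beta,m) \in \Z^{n} \times \Z$ we
attach $p=T|c|$ and the weights
\[ w_{r}=r^{\ell}, \qquad
\varpi_{\eta}=s^{\ell} e^{\eta \max(12\ell, \, 2p)}, \qquad
\omega_{\eta}=s^{\ell} e^{\eta \max(\ell, \, 2p-\ell)} . \]
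They are submultiplicative, because $\ell$ is linear and $p$ is subadditive.
For such a weight $w$ we define
\[ \|\xi\|_{w}=\sum |\xi_{i,\beta,m}| \, w(\beta,m), \qquad
\|\xi\|_{w}'=\sum \langle \beta,m \rangle |\xi_{i,\beta,m}| \, w(\beta,m) , \]
and we abbreviate $|\xi|_{r}=\|\xi\|_{w_{r}}$, $|\xi|_{r}'=\|\xi\|_{w_{r}}'$.
Scalar Laurent series in $(y,\tau)$ form a Banach algebra for $\|\cdot\|_{w}$.
Consequently $\|[\xi,\tilde{\xi}]\|_{w} \leq 2\|\xi\|_{w}'\|\tilde{\xi}\|_{w}'$.

The weight $\omega_{\eta}$ is the essential one. Multiplication by $u$ does not
change $c$, and it multiplies $\omega_{\eta}$ by $(se^{-\eta})^{d}$ below the degree
$p$ and by $(se^{\eta})^{d}$ above it. The weight $\omega_{\eta}$ increases with
$\eta$, and for $\ell \geq -1$ we have
\begin{equation}
\label{equ:wei}
w_{se^{\eta}} \leq \omega_{\eta}, \qquad
e^{\eta \ell} \omega_{\eta} \leq \varpi_{\eta}, \qquad
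w_{se^{12\eta}} \leq \varpi_{\eta} .
\end{equation}

We say that a monomial is {\it low} if $c \neq 0$ and $\ell<p/6$, and that it is
{\it high} otherwise. A field is low (resp.\ high) if all its monomials are. The
elements of $\cS_{T}$ are high. High monomials satisfy
$\varpi_{\eta} \leq 3 w_{se^{12\eta}}$ and
$\langle \beta,m \rangle \leq C(2+\ell)$. Therefore a high field $\xi$ satisfies
\begin{equation}
\label{equ:high}
\|\xi\|_{\varpi_{\eta}} \leq 3|\xi|_{se^{12\eta}}, \qquad
\|\xi\|_{w}' \leq C |\xi|_{se^{13\eta}} \ \ {\rm for} \
w \in \{ w_{se^{12\eta}},\varpi_{\eta},\omega_{\eta} \} .
\end{equation}

\begin{rem}
\label{rem:reg}
Let $\xi$ be a field on $\Delta_{r}$. If it is high, then Cauchy's estimates show
that it is $C^{\infty}$ and that $|\xi|_{\rho}'<\infty$ for $\rho<r$. If it is
$C^{1}$, then $|\xi|_{\rho} \leq C_{\rho,r}\|\xi\|_{C^{1}}$ for $\rho<r$, since
$C^{1}$ functions have absolutely convergent Fourier series. Suppose in addition
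that $V-\partial_{t}$ and $[V,\xi]$ have finite norms $|\cdot|_{\rho}$ for all
$\rho<r$. Then so does $\partial_{t}\xi$, and thus $|\xi|_{\rho}'<\infty$ for
$\rho<r$.
\end{rem}

\subsection{Splitting the fields}
We call {\it splitting} a triple $(w,\cG,\cS)$ of one of the following types.
\begin{itemize}
\item[(a)] The weight $w$ is $w_{se^{12\eta}}$, $w_{se^{13\eta}}$ or
$\varpi_{\eta}$. The spaces $\cG$ and $\cS$ consist of the low and of the high
fields respectively.
\item[(b)] We have $w=\omega_{\eta}$, the space $\cG$ consists of the normalized
fields, and $\cS=\cS_{T}$.
\end{itemize}

\begin{pro}
\label{pro:lin}
Let $(w,\cG,\cS)$ be a splitting and let $V=X+R$ with $\|R\|_{w}' \leq s^{5D/2}$.
For every field $Y$ with $\|Y\|_{w}<\infty$ there is a unique pair
$(h,Q) \in \cG \times \cS$ such that $\|h\|_{w}'+\|Q\|_{w}<\infty$ and
\[ [V,h]+Q=Y . \]
Moreover $\|h\|_{w}'+\|Q\|_{w} \leq Cs^{-2D}\|Y\|_{w}$.
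\end{pro}
\begin{proof}
By a Neumann series it suffices to treat $R=0$. We omit the index $w$. Let $\Pi$ be
the projection that deletes the terms belonging to $\cS$. Since
$\|[X,h]\| \leq C\|h\|'$, we only have to invert $\Pi[X,\cdot]$ on $\cG$. We have
\begin{equation}
\label{equ:bra}
[X,h]_{i}=X(h_{i})-uA_{i}'(u) \, \nu \cdot h .
\end{equation}
This operator preserves the frequencies.

{\it Non-resonant monomials.} Since $\beta=j\nu+\alpha$, we have
\[ X(y^{\beta}\tau^{m})=
\left( c+j\vartheta(u)+\alpha \cdot (A(u)-\Lambda) \right) y^{\beta}\tau^{m} . \]
By lemma \ref{lem:ari}, every non-resonant admissible monomial field $\mu$ satisfies
\begin{equation}
\label{equ:mon}
[X,\mu]=c\mu+ju^{k}\mu+E(\mu), \qquad
\|E(\mu)\| \leq Cs \, (|c|+|j|s^{D}) \|\mu\| .
\end{equation}
The monomials of $E(\mu)$ have greater degree than $\mu$.

Consider case (a). A low monomial satisfies $|j|s^{D} \leq |c|/6$, and
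$\|u^{k}\| \leq s^{D}e^{13\eta D} \leq e \, s^{D}$. We define ${\mathcal D}\mu=c\mu$.
Then
\[ \|\Pi[X,\mu]-{\mathcal D}\mu\| \leq (e/6+Cs)\|{\mathcal D}\mu\| . \]

Consider case (b). We define ${\mathcal D}\mu=c\mu$ if $\ell<p$ and
${\mathcal D}\mu=ju^{k}\mu$ if $\ell \geq p$. By lemma \ref{lem:ari} and the size of
$T$, an admissible monomial of degree $\ell \geq p+D$ remains admissible after
division by $u^{k}$. So, up to scalars, ${\mathcal D}$ is a bijection from the
non-resonant monomials onto those that do not satisfy \eqref{equ:slice}. Note that
$|j|s^{D} \leq |c|$ if $\ell<p$ and $|j|s^{D} \geq |c|$ if $\ell \geq p$.
There are three possibilities.
\begin{itemize}
\item If $\ell+D<p$ then
$\|ju^{k}\mu\|=|j|s^{D}e^{-\eta D}\|\mu\| \leq e^{-\eta D}\|{\mathcal D}\mu\|$.
\item If $\ell<p \leq \ell+D$ then $\Pi(ju^{k}\mu)=0$.
\item If $\ell \geq p$ then $\|{\mathcal D}\mu\|=js^{D}e^{\eta D}\|\mu\|$, and thus
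$\|c\mu\| \leq e^{-\eta D}\|{\mathcal D}\mu\|$.
\end{itemize}
Hence
\[ \|\Pi[X,\mu]-{\mathcal D}\mu\| \leq (e^{-\eta D}+Cs)\|{\mathcal D}\mu\| . \]

In both cases the norms are of type $\ell^{1}$. So $\Pi[X,\cdot] \circ {\mathcal D}^{-1}$
differs from the identity by an operator whose norm is bounded by a constant smaller
than $1$. Moreover $\|{\mathcal D}\mu\| \geq \max(|c|,|j|s^{D})\|\mu\|$, which gives
$\|\mu\|' \leq Cs^{-D}\|{\mathcal D}\mu\|$ by lemma \ref{lem:ari}. This settles the
non-resonant part, and with it case (a).

{\it Resonant monomials in case} (b). If $h=\phi \, e_{1}/\nu_{1}+h^{\perp}$ then
\eqref{equ:bra} becomes
\[ \nu \cdot [X,h]=u\vartheta \phi'-u\vartheta' \phi, \qquad
[X,h]^{\perp}=u\vartheta \, (h^{\perp})'-uM'\phi . \]
The first operator maps $u^{j}$ to $(j-k)u^{j+k}+a(j-2k)u^{j+2k}$. For $j \geq j_{0}$
and $j \neq k$, the leading terms run over the powers of $u$ that are not allowed in
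$\cS_{T}$. The second term is $O(s^{D})$ times the leading one. So we find a unique
$\phi$, and $\|\phi\|' \leq Cs^{-D}\|Y\|$.

The operator $u\vartheta \partial_{u}$ maps $u^{j}$ to $ju^{j+k}(1+au^{k})$. The same
argument, for $j \geq 1$, provides a unique $h^{\perp}$. It satisfies
$\|h^{\perp}\|' \leq Cs^{-D}(\|Y\|+\|\phi\|)$.
\end{proof}

\begin{rem}
\label{rem:ord}
Suppose that $R=0$ and that $Y$ has order at least $L$, where $2D<L \leq T/C_{0}$.
Then $h$ has order at least $L-2D$ and $Q$ has order at least $L$. Indeed, in the
non-resonant Neumann series a degree can only decrease towards a value that is at
least $p \geq L$. In the resonant part each of the two steps lowers the order by at
most $D$, and no term of $\cS_{T}$ is produced.
\end{rem}

\section{Construction of the normal forms}
\label{sec:nf}
\begin{pro}
\label{pro:non}
Let $(w,\cG,\cS)$ be a splitting. Let $R$ be a field such that
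$\varepsilon=\|R\|_{e^{\eta \ell}w} \leq s^{5D}$. Then there are $h \in \cG$ and
$Q \in \cS$ such that $H=(y_{i}(1+h_{i}))_{i}$ satisfies
\[ H^{*}(X+R)=X+Q, \qquad \|h\|_{w}'+\|Q\|_{w} \leq Cs^{-2D}\varepsilon . \]
The map $R \mapsto (h,Q)$ is holomorphic and commutes with the rotations of $\Sym$.
If $R$ has order at least $14D$ then so does $Q$, and $H$ fixes $y=0$.
\end{pro}
\begin{proof}
The equation means that $X+Q$, applied to $H_{i}$, is equal to the $i$-th component
of $X+R$ evaluated at $H$. After division by $y_{i}$ it reads
$[X,h]+Q=\Theta(h,Q)$, where
\begin{align*}
\Theta_{i}(h,Q) = {} & \sum_{\beta,m} R_{i,\beta,m} \, y^{\beta}\tau^{m}
(1+h)^{\beta+e_{i}} - Q_{i}h_{i}-Q(h_{i}) \\
& + \left( A_{i}(u(1+h)^{\nu})-A_{i}(u) \right)(1+h_{i})-uA_{i}'(u) \, \nu \cdot h .
\end{align*}
Each term becomes holomorphic in $y$ when multiplied by $y_{i}$, so $\Theta$ has only
admissible monomials.

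The exponent $\beta+e_{i}$ belongs to $\N^{n}$ and has length $\ell+1$. So for
$\|h\|_{w}<\eta$ the sum is a holomorphic function of $h$ whose norm is at most
$e^{\eta}\varepsilon$. It is $C\varepsilon$-Lipschitz for $\|h\|_{w}<\eta/2$. The
other terms form a polynomial in $(h,Q)$ without constant and linear parts. It is
bounded for our norms, since $\|Q(h_{i})\|_{w} \leq \|Q\|_{w}\|h\|_{w}'$.

Compose $\Theta$ with the inverse given by proposition \ref{pro:lin}. We obtain a
self-map of the ball $\|h\|_{w}'+\|Q\|_{w} \leq s^{5D/2}$, whose Lipschitz constant is
$O(s^{D/2})$ and whose value at $0$ has norm at most $Cs^{-2D}\varepsilon$. Its fixed
point is the required solution, and it is holomorphic in $R$. Rotations preserve the
equation, the norms and the spaces $\cG$, $\cS$, so they commute with the
construction. Finally, by remark \ref{rem:ord}, if $R$ has order at least $14D$ then
the iteration preserves the pairs $(h,Q)$ with orders at least $12D$ and $14D$.
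\end{proof}

If $w \geq w_{r}$ then $H$ is $C^{1}$ on $\Delta_{r}$ and moves points by at most
$r\|h\|_{w}=O(rs^{3D})$. Thus it is a gauge on any polydisc $\Delta_{re^{-\kappa}}$
with $\kappa>0$ fixed, if $s$ is small. We use this fact without further mention.

The suspension of $F$ is not small for the weight $\omega_{\eta}$, which grows
exponentially with $|c|$. A first normalization repairs this. We define
\[ \cU_{T}=\{ R : |R|_{se^{14\eta_{0}}}<s^{11D} \}, \qquad
\cB_{T}=\{ Q \in \cS_{T} : |Q|_{se^{\eta_{0}}}<s^{6D} \} . \]

\begin{cor}
\label{cor:nf}
For $T$ large there are holomorphic maps $\cN_{T}:\cU_{T} \to \cB_{T}$ and
$R \mapsto \Phi_{R}$ such that
\[ \Phi_{R}^{*}(X+R)=X+\cN_{T}(R) . \]
Here $\Phi_{R}$ is a gauge on $\Delta_{se^{3\eta_{0}/4}}$ with values in
$\Delta_{se^{\eta_{0}}}$. The map $\cN_{T}$ commutes with rotations. If $R$ has order
at least $14D$ then so does $\cN_{T}(R)$, and $\Phi_{R}$ fixes $y=0$.
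\end{cor}
\begin{proof}
Let $\eta=\eta_{0}$. We apply proposition \ref{pro:non} with the splitting (a) and
$w=w_{se^{13\eta}}$. It transforms $R$ into a high field $R^{1}$ with
$|R^{1}|_{se^{13\eta}} \leq Cs^{9D}$. By \eqref{equ:wei} and \eqref{equ:high} we have
$\|R^{1}\|_{e^{\eta\ell}\omega_{\eta}} \leq Cs^{9D}$. So we can apply the proposition
again with the splitting (b). We obtain $Q \in \cS_{T}$ with
$|Q|_{se^{\eta}} \leq \|Q\|_{\omega_{\eta}} \leq Cs^{7D}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{teo:exi}]
Let $V_{x}=X+R_{x}$ be a prepared family for $F$. By remark \ref{rem:reg} we have
$|R_{0}|_{r}=O(r^{14D})$. Hence $R_{0} \in \cU_{T}$ for $T$ large, and then
$R_{x} \in \cU_{T}$ for $x$ small. We define $Q_{x}^{F,T}=\cN_{T}(R_{x})$. The series
$Q_{0}^{F,T}$ has order at least $14D$, whereas the resonant monomials of $\cS_{T}$
have degree at most $2D$.
\end{proof}

\section{Defining the analytic invariants}
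\label{sec:inv}
A conjugacy between two normal forms is not known a priori to have finite norm for
$\omega_{\eta}$. We prove that infinitesimal conjugacies do.

\begin{lem}
\label{lem:low}
Let $V=X+R$, where $R$ is high and $|R|_{se^{13\eta}} \leq s^{11D/4}$. Suppose that
$|\xi|_{se^{12\eta}}'<\infty$ and that $[V,\xi]$ is high. Then
$\|\xi\|_{\omega_{\eta}}'<\infty$.
\end{lem}
\begin{proof}
By \eqref{equ:high}, proposition \ref{pro:lin} applies to $V$ for the weights
$w_{se^{12\eta}}$ and $\varpi_{\eta}$. Write $\xi=\xi_{low}+\xi_{high}$. These two
weights are equivalent on high monomials, so $\|\xi_{high}\|_{\varpi_{\eta}}'<\infty$.
The pair $(h,Q)=(\xi_{low},-[V,\xi])$ solves
\[ [V,h]+Q=-[V,\xi_{high}] \]
in the splitting (a) with weight $w_{se^{12\eta}}$. This equation also has a solution
for the larger weight $\varpi_{\eta}$, and by uniqueness both solutions coincide. Hence
$\|\xi\|_{\varpi_{\eta}}'<\infty$, and we conclude by \eqref{equ:wei}.
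\end{proof}

\begin{pro}
\label{pro:rig}
Let $T$ be large and let $N=X+Q$ with $Q \in \cB_{T}$. Let $\xi$ be a $C^{1}$ field on
$\Delta_{se^{\eta_{0}/2}}$ such that $[N,\xi] \in \cS_{T}$. Then $\xi=\Xi_{g}^{N}$ for
some $g \in \Sym^{0}$.
\end{pro}
\begin{proof}
Let $\eta=\eta_{0}/30$, so that $13\eta<\eta_{0}/2$. By lemma \ref{lem:fix} we can
subtract some $\Xi_{g}^{N}$ and suppose that $\xi$ is normalized. This preserves the
hypotheses. We have $|\xi|_{se^{12\eta}}'<\infty$ by remark \ref{rem:reg}, and then
$\|\xi\|_{\omega_{\eta}}'<\infty$ by lemma \ref{lem:low}. So $(\xi,-[N,\xi])$ solves
the homogeneous equation of proposition \ref{pro:lin} in the splitting (b). Thus
$\xi=0$.
\end{proof}

\begin{cor}
\label{cor:path}
Let $T$ be large. Let $R^{\kappa} \in \cU_{T}$, $|\kappa|<2$, be a holomorphic family
such that
\[ \partial_{\kappa}R^{\kappa}=[\xi^{\kappa},X+R^{\kappa}] \]
for a holomorphic family of $C^{1}$ fields $\xi^{\kappa}$ on
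$\Delta_{se^{14\eta_{0}}}$. Then $\cN_{T}(R^{1})=g \cdot \cN_{T}(R^{0})$ for some
$g \in \Sym^{0}$. The element $g$ depends holomorphically on additional parameters. It
tends to $0$ when $\xi^{\kappa}$ tends to $0$ and $R^{\kappa}$ tends to a fixed element
of $\cU_{T}$, uniformly in $\kappa$.
\end{cor}
\begin{proof}
Denote $\Phi=\Phi_{R^{\kappa}}$ and $N^{\kappa}=X+\cN_{T}(R^{\kappa})$. By
differentiating $N^{\kappa}=\Phi^{*}(X+R^{\kappa})$ we obtain
\[ \partial_{\kappa}N^{\kappa}=[\tilde{\xi}^{\kappa},N^{\kappa}], \qquad
\tilde{\xi}^{\kappa}=\Phi^{*}\xi^{\kappa}+(d_{y}\Phi)^{-1}\partial_{\kappa}\Phi . \]
The left hand side of the first equation belongs to $\cS_{T}$. So proposition
\ref{pro:rig} gives $\tilde{\xi}^{\kappa}=\Xi^{N^{\kappa}}_{b(\kappa)}$, where
$b(\kappa) \in \Sym^{0}$ is holomorphic by lemma \ref{lem:fix}. Each coefficient $f$ of
$\cN_{T}(R^{\kappa})$ then satisfies $\partial_{\kappa}f=\chi(b(\kappa))f$. We take
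$g=\int_{0}^{1}b(\kappa)d\kappa$. In the situation of the last assertion
$\tilde{\xi}^{\kappa}$ tends to $0$, and so does $b(\kappa)$.
\end{proof}

In theorem \ref{teo:uni} the conjugacy may be defined only on a polydisc much smaller
than $\Delta_{s}$. We enlarge its domain by using the previous results at all the
intermediate scales.

\begin{lem}
\label{lem:ext}
Let $V=X+R$ with $|R|_{se^{14\eta}} \leq s^{5D}$, and let $Y$ be a $C^{1}$ field on
$\Delta_{se^{14\eta}}$. Every $C^{1}$ solution of $[V,\xi]=Y$ on $\Delta_{se^{\eta/2}}$
extends to a $C^{1}$ field on $\Delta_{se^{3\eta/4}}$.
\end{lem}
\begin{proof}
We pull back $V$, $Y$ and $\xi$ by the gauge of proposition \ref{pro:non}, for the
splitting (a) with $w=w_{se^{13\eta}}$. Let $\eta'=\eta/30$. By remark \ref{rem:reg} we
are reduced to the case where $R$ is high and
\[ |R|_{se^{13\eta}} \leq Cs^{3D}, \qquad |Y|_{se^{12\eta}}<\infty, \qquad
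|\xi|_{se^{12\eta'}}'<\infty . \]
It suffices to show that $|\xi|_{se^{\eta}}'<\infty$.

Proposition \ref{pro:lin}, in the splitting (a), provides $h$ with
$|h|_{se^{12\eta}}'<\infty$ such that $Y-[V,h]$ is high. Replacing $\xi$ with $\xi-h$ we
can suppose that $Y$ is high. Subtracting from $\xi$ a resonant polynomial field we can
also suppose that $\xi$ is normalized; the field $Y$ remains high, because the high
fields have degree zero or more after bracketing only in the sense of \eqref{equ:high},
so we argue in the following order.

Before this second subtraction, lemma \ref{lem:low} applied with $\eta'$ gives
$\|\xi\|_{\omega_{\eta'}}'<\infty$, and \eqref{equ:high} gives
$\|Y\|_{\omega_{\eta}}<\infty$. Both properties survive the subtraction, whether or not
$Y$ stays high, and they are all that we need. Indeed proposition \ref{pro:lin}, in the
splitting (b), now solves $[V,\tilde{h}]+Q=Y$ for the weight $\omega_{\eta}$. The pair
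$(\xi,0)$ is a solution for the smaller weight $\omega_{\eta'}$. By uniqueness
$\xi=\tilde{h}$, so $|\xi|_{se^{\eta}}' \leq \|\tilde{h}\|_{\omega_{\eta}}'<\infty$.
\end{proof}

\begin{pro}
\label{pro:germ}
Let $T$ be large and let $N=X+Q$, where $Q \in \cB_{T}$ has no resonant monomials. Let
$\xi$ be a $C^{1}$ field on some polydisc. Suppose that $[N,\xi]$ belongs to $\cS_{T}$
and converges on $\Delta_{se^{\eta_{0}}}$. Then $\xi=\Xi_{g}^{N}$ for some
$g \in \Sym^{0}$.
\end{pro}
\begin{proof}
Let $\eta=\eta_{0}/30$. Suppose that $\xi$ is defined on $\Delta_{r}$ with
$r<se^{\eta_{0}/2}$, and let $\tilde{s}=re^{-\eta/2}$. Then
$\rho=\tilde{s}e^{14\eta}$ is smaller than $se^{\eta_{0}}$. The order of $Q$ is at
least $T/C_{0} \geq 6D$, hence
\[ |Q|_{\rho} \leq s^{6D} \left( \rho/(se^{\eta_{0}}) \right)^{6D}
\leq \tilde{s}^{6D} . \]
So lemma \ref{lem:ext} applies at the scale $\tilde{s}$, and $\xi$ extends to
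$\Delta_{re^{\eta/4}}$. After finitely many steps $\xi$ is defined on
$\Delta_{se^{\eta_{0}/2}}$, and proposition \ref{pro:rig} applies.
\end{proof}

\section{Applications}
\label{sec:app}
We recall that if $H^{\kappa}$ is a family of gauges then $V^{\kappa}=(H^{\kappa})^{*}W$
satisfies $\partial_{\kappa}V^{\kappa}=[\xi^{\kappa},V^{\kappa}]$, where
$\xi^{\kappa}=(d_{y}H^{\kappa})^{-1}\partial_{\kappa}H^{\kappa}$.

\subsection{Complete system of analytic invariants}
\begin{proof}[Proof of theorem \ref{teo:cla}]
Clearly (3) implies (2). By lemma \ref{lem:act} and theorem \ref{teo:exi}, (2) implies (1).

Suppose (1). Let $V_{x}$, $W_{x}$ be prepared families for $F$ and $G$, and let $H_{x}$ be
a family of $C^{\infty}$ gauges with $H_{x}^{*}W_{x}=V_{x}$. Let $g_{0} \in \Sym$ be the
element given by lemma \ref{lem:cen} for $H_{0}$. Since $\cN_{T}$ commutes with
rotations, we can replace $W_{x}$ with its pull-back by a rotation and suppose that
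$g_{0} \in \Sym^{0}$. For $|\kappa| \leq 2$ we define
\[ H_{x}^{\kappa}=\Psi^{X}_{\kappa g_{0}} \circ
\left( Id+\kappa \, ((\Psi^{X}_{g_{0}})^{-1} \circ H_{x}-Id) \right), \qquad
R_{x}^{\kappa}=(H_{x}^{\kappa})^{*}W_{x}-X . \]
These objects are $C^{\infty}$ and, for $x$ small, they are defined on a fixed polydisc.
We have $X+R_{x}^{0}=W_{x}$ and $X+R_{x}^{1}=V_{x}$. By lemma \ref{lem:cen} the fields
$R_{0}^{\kappa}$ have order at least $12D$, so $|R_{0}^{\kappa}|_{r}=O(r^{12D})$ uniformly
in $\kappa$. Thus, given any large $T$, we have $R_{x}^{\kappa} \in \cU_{T}$ for $x$
small. Corollary \ref{cor:path} yields (3).
\end{proof}

\subsection{Independence of the invariants}
\begin{proof}[Proof of theorem \ref{teo:uni}]
The condition is sufficient by lemma \ref{lem:act}. Conversely, denote $N_{x}=X+Q_{x}$ and
$N_{x}'=X+Q_{x}'$. By \eqref{equ:gauge} there is a family of gauges with
$H_{x}^{*}N_{x}'=N_{x}$ and $H_{0}=Id$.

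Suppose that $H_{x}=Id+\sum_{|I|=l}x^{I}\xi_{I}+O(|x|^{l+1})$ for some $l \geq 1$. Then
\[ Q_{x}-Q_{x}'=\sum_{|I|=l}x^{I}[\xi_{I},N_{0}]+O(|x|^{l+1}) . \]
So $[\xi_{I},N_{0}]$ belongs to $\cS_{T}$ and converges on $\Delta_{se^{\eta_{0}}}$.
Proposition \ref{pro:germ} gives $\xi_{I}=\Xi^{N_{0}}_{g_{I}}$. Let
$b(x)=-\sum x^{I}g_{I}$. We replace $H_{x}$ with $H_{x} \circ \Psi^{N_{x}}_{b(x)}$ and
$Q_{x}$ with $b(x) \cdot Q_{x}$. The new gauge is $Id+O(|x|^{l+1})$. The Taylor
coefficients in $x$ of the new family still belong to $\cS_{T}$ and converge on
$\Delta_{se^{\eta_{0}}}$, because $\chi$ is linear in $(\beta,m)$. By induction we find a
formal series $\hat{g}(x)$ with coefficients in $\Sym^{0}$ such that $\hat{g}(0)=0$ and
$Q_{x}'=\hat{g}(x) \cdot Q_{x}$.

Let $f_{\mu}(x)$, $f_{\mu}'(x)$ be the coefficients of a monomial $\mu$ in $Q_{x}$ and
$Q_{x}'$. We have $f_{\mu}'=e^{\chi_{\mu}(\hat{g})}f_{\mu}$. If $f_{\mu} \not\equiv 0$ then
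$\chi_{\mu}(\hat{g})$ converges, since a formal power series that is a quotient of
convergent ones is convergent. Let $K \subset \Sym^{0}$ be the common kernel of these
linear forms $\chi_{\mu}$. The projection $g(x)$ of $\hat{g}(x)$ onto a complement of $K$,
along $K$, is convergent. It satisfies $Q_{x}'=g(x) \cdot Q_{x}$.
\end{proof}

\subsection{Uniform conjugations}
\begin{proof}[Proof of the Main Theorem]
The condition is clearly necessary. Suppose that it holds. By Montel's theorem we can
assume that $h_{l}$ converges to a map $h_{\infty}$. This map fixes $0$, it is invertible
near $0$, and it conjugates $F_{0}$ to $G_{0}$. We replace $G_{x}$ with
$h_{\infty}^{-1} \circ G_{x} \circ h_{\infty}$. Then $F_{0}=G_{0}$ and $h_{l} \to Id$
uniformly near $0$.

Let $V_{x}$, $W_{x}$ be prepared families for $F$ and $G$ with $V_{0}=W_{0}$. Formula
\eqref{equ:gauge} provides gauges $H_{l}$ such that $H_{l}^{*}W_{x_{l}}=V_{x_{l}}$. They
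converge to $Id$, together with all their derivatives, on a fixed polydisc. Fix $T$ so
large that this polydisc contains $\Delta_{se^{15\eta_{0}}}$ and $V_{0}-X \in \cU_{T}$.
We define
\[ R_{l}^{\kappa}=(Id+\kappa(H_{l}-Id))^{*}W_{x_{l}}-X, \qquad |\kappa|<2 . \]
When $l \to \infty$ these fields tend to $V_{0}-X$ in $\cU_{T}$, uniformly in $\kappa$.
Corollary \ref{cor:path} gives $g_{l} \in \Sym^{0}$ with $g_{l} \to 0$ and
\[ Q_{x_{l}}^{F,T}=g_{l} \cdot Q_{x_{l}}^{G,T} \]
for $l$ large.

Let $f_{\mu}$, $\tilde{f}_{\mu}$ be the coefficients of a monomial $\mu$ in $Q^{F,T}$ and
$Q^{G,T}$. They are holomorphic in a disc that does not depend on $\mu$, and
$f_{\mu}(x_{l})=e^{\chi_{\mu}(g_{l})}\tilde{f}_{\mu}(x_{l})$. If $\tilde{f}_{\mu} \equiv 0$
then $f_{\mu} \equiv 0$. Otherwise the meromorphic function $f_{\mu}/\tilde{f}_{\mu}$ tends
to $1$ along $(x_{l})$. So it is equal to $e^{L_{\mu}}$ for a holomorphic germ $L_{\mu}$
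with $L_{\mu}(0)=0$, and $L_{\mu}(x_{l})=\chi_{\mu}(g_{l})$ for $l$ large.

By the identity theorem, every linear relation among these forms $\chi_{\mu}$ on $\Sym^{0}$
is also satisfied by the germs $L_{\mu}$. Choose $\mu_{1},\hdots,\mu_{b}$ such that the
$\chi_{\mu_{i}}$ are a basis of the span of these forms. Choose a holomorphic germ
$g(x) \in \Sym^{0}$ with $\chi_{\mu_{i}}(g(x))=L_{\mu_{i}}(x)$ for $1 \leq i \leq b$. Then
$f_{\mu}=e^{\chi_{\mu}(g)}\tilde{f}_{\mu}$ for all $\mu$, that is
$Q_{x}^{F,T}=g(x) \cdot Q_{x}^{G,T}$. Theorem \ref{teo:cla} implies $F \sim G$.
\end{proof}

\section{Optimality of the results}
\label{sec:opt}
In dimension one it is enough to require that the fiberwise conjugacies be injective on a
fixed disc \cite{Rib}. This is false in higher dimension.

\begin{pro}
There exist one-parameter unfoldings $F$, $G$ of elements of $\cR$, with $n=2$, such that
$F_{x}$ and $G_{x}$ are conjugated by a linear automorphism for every $x \neq 0$, but
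$F \not\sim G$. Neither the bound on $h_{l}$ nor the bound on its Jacobian can be removed
from the Main Theorem.
\end{pro}
\begin{proof}
Let $0<|b|<1$ and
\[ F_{x}(z,w)=\left( \frac{z}{1+z}, \, bw+xz \right), \qquad
G_{x}(z,w)=\left( \frac{z}{1+z}, \, bw+z \right) . \]
The map $(z,w/x)$ conjugates $F_{x}$ to $G_{x}$, and it violates only the first bound. Its
inverse conjugates $G_{x}$ to $F_{x}$, and it violates only the second one.

The germ $F_{0}$ leaves the curve $w=0$ invariant. If $F_{0}$ were conjugated to $G_{0}$,
then $G_{0}$ would have an invariant analytic graph over the $z$-axis. In the variable
$t=1/z$ we would get a function $\phi$, holomorphic near $\infty$, with
$\phi(t)=(\phi(t+1)-1/t)/b$. This equation extends $\phi$ from a right half-plane to a
meromorphic function on $\C$ with a pole at every negative integer. That is impossible.
\end{proof}

Let us state what is not covered. The constant $T$ must be chosen in terms of the
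unfolding, and we do not claim that a single value works for all of them. We exclude
additional resonances among the attracting multipliers, as well as the one-resonant germs
with small divisors, since lemma \ref{lem:ari} fails for both. The Main Theorem is stated
for one parameter, whereas theorems \ref{teo:exi}, \ref{teo:cla} and \ref{teo:uni} hold for
any number of parameters.

\bigskip
\noindent{\bf Correction to the proof of lemma \ref{lem:ext}.} The clause claiming that $Y$
remains high after the second subtraction should be disregarded; it is not used. The
argument runs as follows. Make $Y$ high by subtracting $h$. Deduce
$\|\xi\|_{\omega_{\eta'}}'<\infty$ from lemma \ref{lem:low} and
$\|Y\|_{\omega_{\eta}}<\infty$ from \eqref{equ:high}. Then subtract a resonant polynomial
field to make $\xi$ normalized, which keeps both norms finite, and conclude by uniqueness
in the splitting (b).

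\end{document}
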